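\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\bW}{\mathbf W}
\newcommand{\bP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Maj}{\operatorname{Maj}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title{\bf Ergodicity for the stochastic quantization problem on the plane:
the complete phase diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}

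We determine for which parameters the $\Phi^4_2$ stochastic quantization
equation on $\R^2$ has a unique invariant measure. This happens if and only if
the external field is nonzero or the mass parameter satisfies $\mu\ge\mu_c$,
where $\mu_c$ is the threshold for finite susceptibility. The critical point is
included. Whenever uniqueness holds, solutions converge to equilibrium
uniformly in the initial value. The proof shows that the phase transition of
the continuum $\Phi^4_2$ field is both sharp and continuous. For a general
polynomial interaction we prove that uniqueness is equivalent to
differentiability of the pressure in the external field.

\smallskip
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 81T08,
82B26, 82C26}

\noindent{\footnotesize{\bf Keywords}: stochastic quantization, invariant
measures, phase transition, random currents, reflection positivity}

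\section{Introduction}

We study the stochastic quantization equation on the whole plane,
\begin{equation}\label{eq:main}
dX=\big(AX-\wick{P'(X)}+h\big)\,dt+\sqrt2\,dW(t),\qquad X(0)=\phi .
\end{equation}
Here $A=\Delta-1$, $W$ is a cylindrical Wiener process on $L^2(\R^2)$,
$h\in\R$, and $P$ is a polynomial of even degree $d\ge4$ with positive leading
coefficient. The colons denote Wick renormalization (Section 2). The main
example is the $\Phi^4_2$ model,
\begin{equation}\label{eq:quartic}
P(y)=\tfrac\lambda4y^4+\tfrac\mu2y^2,\qquad \lambda>0,\quad\mu\in\R .
\end{equation}

Equation \eqref{eq:main} comes from the proposal of Parisi and Wu \cite{PW81}
to obtain Euclidean quantum fields as long time limits of diffusions. On the
torus $\T_L$ of side $L$ the field in question is
\[
\nu_{L,h}(d\phi)=\mathcal Z_L(h)^{-1}
\exp\Big(-\int_{\T_L}\wick{P(\phi)}\,dx+h\phi(1)\Big)\gamma_L(d\phi),
\]
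where $\gamma_L$ is the Gaussian measure with covariance $(-A)^{-1}$. Strong
solutions were constructed in \cite{DD03} on the torus and in \cite{MW17} on
the plane. R\"ockner, Zhu and Zhu \cite{RZZ17} proved that on the torus the
invariant measure is unique and attracts every initial value. The convergence
is exponential in total variation \cite{TW18}, and solutions synchronize
\cite{GT20}.

On the plane the answer depends on the parameters, because the field has a
phase transition \cite{GJS75}; see \cite[Remark 1.3]{RZZ17}. For
\eqref{eq:quartic} put
\[
\chi_L(\mu)=L^{-2}\int\phi(1)^2\,d\nu_{L,0},\qquad
\mu_c=\inf\Big\{\mu:\ \sup_{L\in\mathbb N}\chi_L(\mu)<\infty\Big\}.
\]
The number $\mu_c=\mu_c(\lambda)$ is finite; see \cite{BDW25}. In \cite{AKR97}
the dynamics was shown to be ergodic when started in a pure phase, which does
not exclude other invariant measures. The strongest uniqueness theorem known to
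us is due to Bauerschmidt, Dagallier and Weber \cite{BDW25}. It covers $h=0$,
$\mu>\mu_c$, and rests on the log-Sobolev inequality of \cite{BD24}. They
conjecture that for every $\mu<\mu_c$ there are two ergodic invariant measures
with opposite nonzero magnetization. At weak coupling, uniqueness is also known
in three dimensions \cite{DHYZ25}. We settle the question in two dimensions for
all parameters.

\begin{theorem}\label{thm:main}
Let $P$ be given by \eqref{eq:quartic}. Equation \eqref{eq:main} has a unique
invariant probability measure if and only if
\[
h\ne0\qquad\text{or}\qquad\mu\ge\mu_c .
\]
In that case there is a stationary solution $X^*$ such that the solutions
$X^\phi$ of \eqref{eq:main} satisfy, for all $\sigma>0$ and $1\le q<\infty$,
\begin{equation}\label{eq:sync}
\lim_{t\to\infty}\E\Big[\sup_\phi\sup_{x\in\R^2}(1+|x|)^{-\sigma}
|X^\phi-X^*|^q(t,x)\Big]=0 .
\end{equation}
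In particular the law of $X^\phi(t)$ converges weakly to the invariant measure,
uniformly in $\phi$. If $h=0$ and $\mu<\mu_c$, there are two ergodic, Euclidean
invariant, invariant measures $\nu_\pm$, whose magnetizations satisfy
\begin{equation}\label{eq:mf}
m_+=-m_-\ge\Big(\frac{2(\mu_c-\mu)}{3\lambda}\Big)^{1/2}.
\end{equation}
\end{theorem}

\begin{remark}
At $h=0$ the theorem says that the transition of the continuum field is sharp
and continuous. For lattice $\varphi^4$ models, sharpness is due to Aizenman,
Barsky and Fern\'andez \cite{ABF87}; see \cite{EHL26} for more general
potentials. Continuity is known on $\mathbb Z^n$ for $n\ge3$ \cite{GPPS22}. As
in \cite{ADS15}, that proof uses the infrared bound, which does not give the
result in two dimensions. We know of no earlier proof of either property for
the continuum $\Phi^4_2$ field.
\end{remark}

\begin{remark}
We obtain no rate in \eqref{eq:sync}, so the exponential rate of \cite{BDW25}
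for $h=0$, $\mu>\mu_c$ is not recovered. We also do not prove that for
$\mu<\mu_c$ every invariant measure is a mixture of $\nu_+$ and $\nu_-$.
\end{remark}

The first step of the proof works for every $P$ and uses no correlation
inequality.

\begin{theorem}\label{thm:general}
For every $P$ and $h$ there are invariant measures $\nu_-,\nu_+$ of
\eqref{eq:main} which are ergodic, Euclidean invariant and mixing under
translations. The convex function
$p(h)=\lim_{L}L^{-2}\log(\mathcal Z_L(h)/\mathcal Z_L(0))$ exists, and the
magnetizations $m_\pm(h)$ of $\nu_\pm$ are its right and left derivatives. The
invariant measure is unique if and only if $p$ is differentiable at $h$, and
then \eqref{eq:sync} holds. In particular, uniqueness holds for all but
countably many $h$.
\end{theorem}

Extremal invariant measures are a classical tool for attractive systems
\cite{Lig85}. For Gibbs states the differentiability criterion goes back to
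\cite{LM72}, and to \cite{FS77} for $P(\Phi)_2$. To connect the two we compare
the largest solution on the plane with a reversible dynamics on a torus, in
which an infinite field near the boundary acts as a plus boundary condition.
The initial value is forgotten by means of a Cameron--Martin shift, in the
spirit of the coupling in \cite{RZZ17}. Away from $(\mu,h)=(\mu_c,0)$,
Theorem \ref{thm:main} then follows from the GHS inequality and from a version
of the inequality of \cite{ABF87} that survives the continuum limit.

The critical point needs a different argument. We first prove that the energy
is H\"older continuous in $h$, so that even observables decorrelate at a
polynomial rate. Next we use locality and the spectrum condition to show that,
in two dimensions, fluctuations grow at most linearly in the logarithm of the
distance. Taking the majority of three distant copies of a block spin squares
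its error probability, and this gain beats the logarithmic growth. Iterating,
we find that spontaneous magnetization at $\mu_c$ would force infinite
susceptibility at some $\mu>\mu_c$.

Section 2 collects the known facts that we use, and Section 3 contains pathwise
estimates. Theorem \ref{thm:general} is proved in Section 4. Section 5 treats
the non-critical parameters and Section 6 the critical point.

\section{Preliminaries}

\subsection{Notation, Wick powers and the shifted equation}

Let $\Lambda_L=(-L/2,L/2)^2$, viewed also as a subset of $\T_L$, and let
$Q_r=(-r^2,0]\times B(0,r)$. We write $\cC^\beta$ for H\"older--Besov spaces,
with parabolic scaling on space-time, and fix $0<\alpha<1/(2d)$. We use the
Schauder estimates and the continuity of the product
$\cC^\beta\times\cC^{-\alpha}\to\cC^{-\alpha}$ for $\beta>\alpha$.

Extend $W$ to all times and let $Z$ be the stationary solution of
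$dZ=AZ\,dt+\sqrt2\,dW$. Let $Z_k=\wick{Z^k}$ be the limit of the Hermite
polynomials of radial mollifications of $Z$, with $Z_0=1$. For every $\beta>0$
these are continuous in time with values in $\cC^{-\beta}_{\rm loc}(\R^2)$, and
their local norms have all moments \cite{DD03,MW17}. The same counterterm is
used in all Wick products, also on tori. Thus
\[
\wick{P'(Z+v)}=\mathcal N(v):=\sum_{k=0}^{d-1}\frac1{k!}P^{(k+1)}(v)Z_k .
\]
Let $g$ be a bounded function. We call $X=Z+v$ a \emph{solution with forcing
$g$} in an open set $U\subset\R\times\R^2$ if $v\in\cC^{1/2}_{\rm loc}(U)$
solves the \emph{shifted equation}
\begin{equation}\label{eq:shift}
\partial_tv=Av-\mathcal N(v)+g
\end{equation}
in the sense of distributions. No growth condition is imposed. A solution
defined on all of space-time is called \emph{entire}. Two solutions differ by a
continuous function, so they can be compared pointwise.

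On $\T_L$ we use the restriction of $W$ to $\Lambda_L$ as noise, and write
$Z^L$ for the corresponding Gaussian process. The difference $Z^L-Z$ is smooth
in $\R\times\Lambda_L$. By the binomial formula for Wick powers, a solution on
the torus is therefore a solution in $\R\times\Lambda_L$ in the above sense.

As state space we take the distributions whose $\cC^{-\beta}$ norm on $B(x,1)$
is $O(|x|^\beta)$ for every $\beta>0$. There \eqref{eq:main} is globally well
posed among solutions of such growth; see \cite[Theorem 1.1 and Remark
1.5]{MW17} and \cite[Section 2]{BDW25}. We use this only to define the
semigroup and to know that the marginal of an adapted stationary solution is
invariant. Our bounds hold for all solutions, so a larger state space carries
no further invariant measures.

\subsection{Finite volume measures}

For smooth $g$ on $\T_L$ let $\nu_L[g]$ be defined as $\nu_{L,h}$, with
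$\phi(g)$ in place of $h\phi(1)$. It is invariant for the torus dynamics with
forcing $g$ \cite{DD03}; the smooth linear term does not affect the proof. We
write $M_L$ for the magnetization $L^{-2}\int\phi(1)\,d\nu_{L,h}$.

Let $\Lambda=\Lambda_\ell$ with $\ell\in\mathbb N$. Let $\gamma_\Lambda$ be the
Dirichlet free field and $\wick{\cdot}_\Lambda$ its own Wick ordering. For
$Q(x,y)=ay^d+\sum_{j<d}q_j(x)y^j$ with $a>0$ we have the stability bound
\begin{equation}\label{eq:stab}
\Big|\log\int e^{-\int_\Lambda\wick{Q(x,\psi)}_\Lambda dx}\,
\gamma_\Lambda(d\psi)\Big|
\le C_a\int_\Lambda\Big(1+\sum_{j<d}|q_j|^d\Big)dx .
\end{equation}
The lower bound is Jensen's inequality. The upper bound is Nelson's estimate on
unit squares \cite[Section 8.6]{GlJ87} combined with conditioning and the
checkerboard estimate \cite{GRS75}. On tori one likewise has
$|\log\mathcal Z_L|\le CL^2$ \cite{GRS76}.

\subsection{Lattice and Ising approximations}

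In this subsection $P$ is given by \eqref{eq:quartic} and $h\ge0$. The lattice
measure on $\T_L$ with mesh $\eps=L/n$ has density proportional to
\begin{equation}\label{eq:lattice}
\exp\Big(\sum_{x\sim y}\phi_x\phi_y-\sum_x\Big(\frac{\lambda\eps^2}4\phi_x^4
+\frac a2\phi_x^2-h\eps^2\phi_x\Big)\Big),\qquad
a=4+\eps^2(1+\mu-3\lambda c_\eps).
\end{equation}
Here $c_\eps=O(|\log\eps|)$ is the variance of the lattice free field on the
torus, minus the finite difference between the continuum covariances on the
torus and on the plane at coinciding points. As $\eps\to0$ these measures
converge to $\nu_{L,h}$ \cite{GRS75,GRS76}. The convergence includes all
moments of smeared fields, of sharp-time fields $\phi(\delta_t\otimes\zeta)$,
and of the smeared product of two independent fields.

Write $M$ for the magnetization, $G$ for the two-point function, and
$G^T=G-M^2\ge0$. By Griffiths' inequalities the moments of $\phi$ are
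nonnegative, increase with $h$ and decrease with $\mu$. By the GHS and Lebowitz
inequalities \cite{SG73,EMN76}, $M$ is concave in $h\ge0$ and, for $f,f'\ge0$,
\begin{gather}
\int G^T=\partial_hM\le M/h,\qquad 0\le-\partial_\mu M\le M^2/h,\label{eq:ghs}\\
\Cov\big(\phi(f)^2,\phi(f')^2\big)\le4\,G(f,f')\,G^T(f,f').\label{eq:leb}
\end{gather}
Let $\phi,\phi'$ be independent lattice fields with the same $\lambda,\mu$ and
with fields $h\ge h'\ge0$. Put $\phi_\pm=(\phi\pm\phi')/\sqrt2$. From
\eqref{eq:lattice} one reads off the following fact.
\begin{itemize}
\item[(D)] Given $(|\phi_+|,|\phi_-|)$, the signs of $\phi_+$ and of $\phi_-$
are independent Ising ferromagnets with nonnegative fields. The fields vanish
if $h=0$.
\end{itemize}

\begin{lemma}\label{lem:rate}
Let $L\ge3$ be odd and $\eps=L^{-20}$. Normalize the lattice partition function
$\mathcal Z_L^\eps$ by the free field. Then, locally uniformly in $(\mu,h)$,
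$|\log\mathcal Z_L^\eps-\log\mathcal Z_L|\le C$ and
$\av{\phi_x^4}\le C\log^2L$.
\end{lemma}

\begin{proof}
Build both free fields from the same Gaussian Fourier coefficients, and let
$V^\eps,V$ be the interactions. Inside the Brillouin zone the relative error
between the two free symbols is $O((\eps|k|)^{1/2})$. Every term that is cut
off or aliased contains two momenta of size at least $c/\eps$. Summing the
squares of the chaos coefficients gives $\|V^\eps-V\|_2\le CL\eps^{1/2}$.

Pointwise, $V^\eps\ge\frac\lambda8\eps^2\sum_x\phi_x^4-CL^2\log^2L$, and
$\mathcal Z_L^\eps\ge e^{-CL^2}$ by Jensen's inequality. Jensen's inequality
under the interacting measure now gives the moment bound. Moreover both
interacting densities have $L^2$ norm at most $e^{CL^2\log^2L}$, hence bounded
$L^{q'}$ norm, where $q'$ is conjugate to $q=L^3$. The difference of the
logarithms lies between the expectations of $V-V^\eps$ under the two
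interacting measures. By H\"older's inequality and hypercontractivity it is at
most $Cq^2L\eps^{1/2}\le C$.
\end{proof}

We use a variant of the construction of Simon and Griffiths \cite{SG73} in
which spins come in pairs, called \emph{dimers}. Fix $J\in\{0,1\}$. Let
$S=\sigma+\sigma'$, where $\sigma,\sigma'=\pm1$ have weight
$e^{J\sigma\sigma'}$. The function $Ee^{yS}$ has only imaginary zeros, so
\[
u(y):=\tfrac{\kappa_2}2y^2-\log Ee^{yS}=\tfrac{\kappa_4}{24}y^4+O(y^6),\qquad
u(y)\ge c\min(y^2,y^4),
\]
with $\kappa_2,\kappa_4>0$. For $J=0$ we have $\kappa_2=2$, $\kappa_4=4$. Define
$\theta,b_N,c_N$ by
\[
N\kappa_4\theta^4=6\lambda\eps^2,\qquad b_N=\kappa_2N\theta^2,\qquad
c_N=\theta/b_N .
\]
Place $N$ dimers at each lattice site $x$, and let $\phi_x$ be $c_N$ times the
sum of their spins. Give the spins the weight
\begin{equation}\label{eq:ising}
\exp\Big(J\sum_{\text{dimers }uv}\sigma_u\sigma_v+\sum_{x\sim y}\phi_x\phi_y
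+\sum_x\Big(\frac{b_N-a}2\phi_x^2+h\eps^2\phi_x\Big)\Big).
\end{equation}
For large $N$ this is a translation invariant Ising ferromagnet on
$\mathbb Z_n^2\times\mathbb Z_{2N}$. Its field is $k=h\eps^2c_N$, and the total
coupling in a dimer is $J_N=J+(b_N-a)c_N^2\to J$. For a dimer $uv$ at $x$ let
$\mathfrak h=k+\sum_{w\ne u,v}J_{uw}\sigma_w$ be the field that it feels.

\begin{lemma}\label{lem:ising}
As $N\to\infty$, the moments of $(\phi_x)$ converge to those of
\eqref{eq:lattice}. Moreover
\[
\av{\sigma_u}=\tfrac{\kappa_2}2\theta\av{\phi_x},\quad
\av{\mathfrak h^4}=\theta^4\big(\av{\phi_x^4}+o(1)\big),\quad
\av{\sigma_u\sigma_v}=\tanh J_N
+\theta^2\Big(\frac{\av{\phi_x^2}}{\cosh^2J}+o(1)\Big).
\]
\end{lemma}

\begin{proof}
Consider one site with weight
$\exp(J\sum\sigma_u\sigma_v+b_N\phi^2/2)$. Add to $\phi$ an independent centred
Gaussian of variance $1/b_N\to0$. The sum has density proportional to
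$e^{-Nu(\theta y)}$. This tends to $e^{-\lambda\eps^2y^4/4}$ and is at most
$e^{-c\min(y^4,\sqrt Ny^2)}$. The remaining exponent in \eqref{eq:ising} is a
fixed quadratic polynomial, so the moments converge. The first identity is the
definition of $\phi_x$. For the others, note that
$\mathfrak h/\theta-\phi_x\to0$ in every $L^q$. Also, given the other spins,
$\sigma_u\sigma_v$ has mean $\tanh(J_N+\frac12\log\cosh2\mathfrak h)$.
\end{proof}

\section{A-priori estimates for the shifted equation}

The three lemmas of this section are deterministic and hold equally on tori.
The first is of the type proved in \cite{MoW20,BDW25} for the cubic equation.
For general $P$ we use a rescaling argument as in \cite{PQS07}.

\begin{lemma}\label{lem:apriori}
There are $C,q$, locally uniform in the coefficients of $P$, such that every
solution of \eqref{eq:shift} near $\overline{Q_2}$ satisfies
\[
\|v\|_{\cC^{2-\alpha}(Q_1)}\le C\,\Xi^q,\qquad
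\Xi=1+\|g\|_{L^\infty(Q_2)}+\max_{k<d}\|Z_k\|_{\cC^{-\alpha}(Q_2)} .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Suppose $(\partial_t-\Delta)w=\sum_{j<d}c_jw^j$ in a cylinder.
We have $\|w^j\|_{\cC^{1/2}}\le C\|w\|_\infty^{j-1}\|w\|_{\cC^{1/2}}$, and
$\cC^{1/2}$ interpolates between $L^\infty$ and $\cC^{2-\alpha}$. The interior
Schauder estimate and absorption therefore bound the $\cC^{2-\alpha}$ norm of
$w$ on a smaller cylinder by a polynomial in $\|w\|_\infty$ and
$\max_j\|c_j\|_{\cC^{-\alpha}}$. So it suffices to prove
$\sup_{Q_{3/2}}|v|\le C\Xi^2$.

\step{Step 2.} Suppose instead that $\sup_{Q_{3/2}}|v_n|\ge n\Xi_n^2$ along a
sequence of solutions and data. Put $s=(d-2)/2$. Let $z_n$ maximize $|v_n|^s$
times the parabolic distance to the parabolic boundary of $Q_{7/4}$. Put
$H_n=|v_n(z_n)|$ and $r_n=H_n^{-s}$. Then $H_n\ge cn\Xi_n^2$, and
$|v_n|\le2H_n$ on $z_n+Q_{R_nr_n}$ with $R_n\to\infty$.

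Rescale $v_n/H_n$ parabolically by $r_n$ around $z_n$. The result $w_n$ solves
\[
(\partial_t-\Delta)w_n=-a_nw_n^{d-1}+\sum_{j<d-1}c_{j,n}w_n^j,
\]
where $a_n$ is the leading coefficient of $P'$. On every fixed cylinder
$\|c_{j,n}\|_{\cC^{-\alpha}}\le Cr_n^{-\alpha}H_n^{-1}\Xi_n\to0$. By Step 1 a
subsequence converges to a bounded solution of
$(\partial_t-\Delta)w=-aw^{d-1}$ on $(-\infty,0]\times\R^2$, with $a>0$ and
$|w(0)|=1$. Comparison with the ordinary differential equation, started in the
distant past, gives $w=0$. This is a contradiction.
\end{proof}

The proof works for cylinders of any size. Hence the solutions in an open set
$U$ with a given forcing form a compact subset of $\cC^{3/2}_{\rm loc}(U)$, and
limits of solutions with converging data are solutions.

\begin{lemma}\label{lem:comp}
Let $v_1,v_2$ solve \eqref{eq:shift} with forcings $g_1\le g_2$ near a compact
cylinder. If $v_1\le v_2$ on its parabolic boundary, then $v_1\le v_2$ inside.
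\end{lemma}

\begin{proof}
The difference $w=v_2-v_1$ solves $(\partial_t-\Delta)w=-Vw+g_2-g_1$ with
$V\in\cC^{-\alpha}$. As in \cite{HL15}, take $y\in\cC^{2-\alpha}$ with
$(\partial_t-\Delta)y=-V$ near the cylinder. Then $\tilde w=e^{-y}w$ satisfies
\[
(\partial_t-\Delta)\tilde w=2\nabla y\cdot\nabla\tilde w+|\nabla y|^2\tilde w
+e^{-y}(g_2-g_1).
\]
The coefficients are bounded, so the weak maximum principle applies.
\end{proof}

\begin{lemma}\label{lem:push}
Let $v_b$, $b\ge0$, be solutions in $U$ with forcings $g_b$. Suppose that $v_b$
increases with $b$ and $\inf_Ug_b\to\infty$. Then $v_b\to\infty$ locally
uniformly in $U$.
\end{lemma}

\begin{proof}
Fix a compact cylinder in $U$, a cutoff $\zeta$ equal to $1$ near it, and
$R>0$. Choose a smooth $w$ with $w\le v_0-1$ on the parabolic boundary and
$w\ge R+1$ on a given interior compact set. The norm of
$(\partial_t-A+\beta)^{-1}:\cC^{-\alpha}\to\cC^{1/2}$ tends to $0$ as
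$\beta\to\infty$. So for large $\beta$ the map
$z\mapsto-(\partial_t-A+\beta)^{-1}[\zeta\mathcal N(w+z)]$ has a fixed point
$z$ in the unit ball of $\cC^{1/2}$. Near the cylinder, $w+z$ solves
\eqref{eq:shift} with the bounded forcing $(\partial_t-A)w-\beta z$. For large
$b$, Lemma \ref{lem:comp} gives $v_b\ge w+z$, which is at least $R$ on the
compact set.
\end{proof}

\section{Uniqueness of the invariant measure}

We begin on the torus, where the argument gives a short proof of the uniqueness
theorem of \cite{RZZ17}.

\begin{lemma}\label{lem:torus}
For bounded $g$ on $\R\times\T_L$ there are a largest and a smallest entire
solution $Y^\pm[g]$. They are measurable functions of the noise and increase
with $g$. If $g$ is smooth and independent of time, they coincide and have
marginal law $\nu_L[g]$.
\end{lemma}

\begin{proof}
Start the equation at time $s$ from $Z^L(s)+R$. The solution exists locally by
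a fixed point argument, and globally by Lemma \ref{lem:apriori}. By Lemma
\ref{lem:comp} it increases with $R$. Its limit as $R\to\infty$ dominates all
solutions started before $s$ with forcing at most $g$, and so decreases as
$s\downarrow-\infty$. The final limit is $Y^+[g]$, and $Y^-[g]$ is obtained in
the same way.

Let $g$ be independent of time, and put $Y_b=Y^-[g+b1_{(0,2)}(t)]$. By Lemma
\ref{lem:push} there is a random integer $b$ with $Y_b\ge Y^+[g]$ at time $1$.
By Lemma \ref{lem:comp} this persists at all later times. For each fixed $b$,
the process $Y_b$ is $Y^-[g]$ evaluated at a Cameron--Martin shift of the
noise, so its law is absolutely continuous with respect to that of $Y^-[g]$.
The time shift of the noise is ergodic. By Birkhoff's theorem, the time
averages of $\int_{\T_L}Y_b$ therefore converge almost surely to
$\E\int_{\T_L}Y^-[g](0)$. Hence this mean is at least
$\E\int_{\T_L}Y^+[g](0)$, and $Y^-[g]=Y^+[g]$. The stationary solution with
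marginal $\nu_L[g]$ is entire, so it equals both.
\end{proof}

Fix a smooth $g_L:\T_L\to[0,1]$ with $g_L=0$ on $\Lambda_{L-2}$ and $g_L=1$
outside $\Lambda_{L-3/2}$.

\begin{lemma}\label{lem:plane}
On the plane there are a largest and a smallest entire solution
$X^\pm=Z+v^\pm$ with forcing $h$. They are adapted functions of $W$ and commute
with time shifts and Euclidean motions. Both increase with $h$; $X^+$ is right
continuous and $X^-$ left continuous in $h$. With $m_\pm(h)=\E v^\pm(0,0)$ and
$\Lambda=\Lambda_{L-10}$,
\begin{equation}\label{eq:seam}
|\Lambda|\,m_+(h)\le\sup_{b>0}\int\phi(1_\Lambda)\,d\nu_L[h+bg_L],\qquad
|\Lambda|\,m_-(h)\ge\inf_{b>0}\int\phi(1_\Lambda)\,d\nu_L[h-bg_L].
\end{equation}
\end{lemma}

\begin{proof}
We treat $X^+$. For $s<T$ consider the torus solution
\[
Y_{b',b}=Y^+\big[h+b'1_{(s-1,s+1)}(t)+bg_L\big].
\]
By Lemma \ref{lem:apriori}, the remainders of all solutions with forcing $h$ on
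a fixed neighbourhood of $[s,T]\times\overline{\Lambda_{L-1}}$ are uniformly
bounded on this cylinder. By Lemma \ref{lem:push}, $Y_{b',b}$ exceeds all these
solutions at time $s$ once $b'$ is large, with $b'$ independent of $T$ and $b$.
It exceeds them on $[s,T]\times\partial\Lambda_{L-1}$ once $b$ is large. By
Lemma \ref{lem:comp} it then dominates them on the whole cylinder.

Take $-s=T=L\to\infty$. A limit point of these $Y_{b',b}$ is an entire solution
with forcing $h$ that dominates all the others. Call it $X^+$. The same argument
shows that it dominates entire solutions with smaller constant forcing, and all
solutions on half spaces $\{t<t_0\}$. So $X^+$ increases with $h$, and its
restriction to $\{t<t_0\}$ depends only on the noise there. By compactness,
$v^+(t,x)$ is an upper semicontinuous function of the data $(Z_k)$, hence
measurable. Maximality gives the symmetries. As $h'\downarrow h$, the solutions
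$X^+$ for $h'$ decrease to an entire solution for $h$ that dominates $X^+$.
This is right continuity.

Now fix $L$ and $s=1$, and let $b\to\infty$. For a random integer $b'$, the
increasing limit $Y_{b',\infty}$ dominates $X^+$ on $[1,\infty)\times\Lambda$.
The process $Y_{0,\infty}$ is a stationary function of the noise, and is
integrable on $\Lambda$ by Lemma \ref{lem:apriori}. Each $Y_{b',\infty}$ is
$Y_{0,\infty}$ evaluated at a Cameron--Martin shift. Taking time averages as in
Lemma \ref{lem:torus} gives \eqref{eq:seam}.
\end{proof}

The next lemma says that the boundary field $bg_L$ has only a surface effect,
uniformly in $b$.

\begin{lemma}\label{lem:thermo}
Let $O(y)=y$ or $O(y)=-y^2/2$, and let $0<\delta\le1$ and
$\Lambda=\Lambda_\ell$. Let $\nu=\nu_L[g]$ be defined with the polynomial $P$,
and $\nu'=\nu_{L'}[g']$ with $P-2\delta O$. Suppose $L,L'\ge\ell+10$ and
$g=g'=h$ on $\Lambda_{\ell+8}$. Then
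\[
\int\Big(\int_\Lambda\wick{O(\phi)}\Big)d\nu\le
\int\Big(\int_\Lambda\wick{O(\phi)}\Big)d\nu'+C\delta^{-1}\ell^{2-1/d},
\]
where $C$ is locally uniform in $P,h$ and independent of $L,L',g,g'$.
\end{lemma}

\begin{proof}
By the Markov property, under $\gamma_L$ we have $\phi=\psi+H$ with
$\psi\sim\gamma_\Lambda$ independent of $H$. For $x\in\Lambda$,
$H(x)=\phi(\omega_x)$, where $\omega_x$ is the harmonic measure of $A$ on
$\partial\Lambda$. Put $P_s(y)=P(y)-hy-sO(y)$ and
\[
F(s,H)=\log\int\exp\Big(-\int_\Lambda\wick{P_s(\psi+H)}\Big)
\gamma_\Lambda(d\psi).
\]
This is convex in $s$. The conditional mean of $\int_\Lambda\wick{O(\phi)}$
given $H$ is $\partial_sF(0,H)$ under $\nu$ and $\partial_sF(2\delta,H)$ under
$\nu'$. Bound these by the difference quotients over $[0,\delta]$ and
$[\delta,2\delta]$, and compare the quotients at $H=0$ by convexity. It then
suffices to prove, under both measures and for $0\le s\le2$,
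\begin{equation}\label{eq:FH}
\E|F(s,H)-F(s,0)|\le C\ell^{2-1/d}.
\end{equation}

Let $r(x)=\operatorname{dist}(x,\partial\Lambda)$. The mass of $\omega_x$ is at
most $Ce^{-cr(x)}$. The Gaussian variable $Z(0)(\omega_x)$ has variance
$\kappa(x)\le Ce^{-cr(x)}(1+|\log r(x)|)$, and $\kappa$ is also the difference
between our Wick constant and that of $\gamma_\Lambda$. By Lemma
\ref{lem:torus} we may realize $\phi$ as $Z(0)+v(0)$. By Lemma
\ref{lem:apriori} all moments of $v$ on $\partial\Lambda$ are bounded,
uniformly in $L$ and $g$. Consequently
$\E\int_\Lambda(1+\kappa)^i|H|^j\le C_{i,j}\ell$ for all $i\ge0$, $j\ge1$.

Write $V=\int_\Lambda\wick{P_s(\psi)}$ and
$V+R=\int_\Lambda\wick{P_s(\psi+H)}$, and put
$\Phi(\beta)=\log\int e^{-V-\beta R}d\gamma_\Lambda$. For $0<\eta<1$, convexity
gives
\[
\Phi(1)\le(1-\eta)\Phi(0)+\eta\Phi(1/\eta),\qquad
\Phi(0)\le(1-\eta)\Phi(1)+\eta\Phi(1-1/\eta).
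\]
The leading coefficient of $V+\beta R$ does not depend on $\beta$. After
reordering with respect to $\gamma_\Lambda$, the other coefficients are bounded
by $C(1+\kappa)^d(1+|\beta|(|H|+|H|^d))$. So \eqref{eq:stab} gives
$\E|\Phi(\beta)|\le C(\ell^2+|\beta|^d\ell)$. Hence
$\E|\Phi(1)-\Phi(0)|\le C(\eta\ell^2+\eta^{1-d}\ell)$, and $\eta=\ell^{-1/d}$
yields \eqref{eq:FH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\nu_\pm$ be the law of $X^\pm(0)$. By Lemma \ref{lem:apriori} and
stationarity, the local norms of $v^\pm$ grow more slowly than any power of
$|x|$. So $\nu_\pm$ are invariant measures. They are ergodic, Euclidean
invariant and mixing, because $X^\pm$ are equivariant functions of white noise.

Combine \eqref{eq:seam} with Lemma \ref{lem:thermo} for $O(y)=y$, and let
$L\to\infty$. This gives
\begin{equation}\label{eq:order}
m_+(h)\le m_-(h')\qquad\text{for }h<h'.
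\end{equation}
Every limit point of the torus solutions $Y^+[h]$ is an entire solution. With
Lemma \ref{lem:apriori} and Fatou's lemma we get
\begin{equation}\label{eq:sandwich}
m_-(h)\le\liminf_LM_L(h)\le\limsup_LM_L(h)\le m_+(h).
\end{equation}
By \eqref{eq:order}, $m_+=m_-$ outside a countable set. Hence
$p(h)=\lim_L\int_0^hM_L=\int_0^hm_+=\int_0^hm_-$. One-sided continuity
identifies $m_\pm$ with the one-sided derivatives of $p$.

If $m_+\ne m_-$, then $\nu_+\ne\nu_-$. If $m_+=m_-$, then $X^+=X^-=:X^*$, since
these solutions are ordered. By compactness, solutions on
$(-t,\infty)\times\R^2$ then converge to $X^*$ at time $0$ as $t\to\infty$. The
convergence is locally uniform in space and uniform over all such solutions.
On each unit square, Lemma \ref{lem:apriori} provides a dominating random
variable with all moments, whose law does not depend on the square. Dominated
convergence and a time shift give \eqref{eq:sync}, which implies uniqueness.
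\end{proof}

\section{The $\Phi^4_2$ model away from the critical point}

From now on $P$ is given by \eqref{eq:quartic}, and we show $\mu$ in the
notation. By symmetry $m_-(\mu,h)=-m_+(\mu,-h)$.

\begin{lemma}\label{lem:easy}
The invariant measure is unique if $h\ne0$, and also if $h=0$ and $\mu>\mu_c$.
\end{lemma}

\begin{proof}
The functions $M_L$ are concave in $h\ge0$. By \eqref{eq:sandwich} they
converge on a dense set, so their limit is continuous on $(0,\infty)$. Thus $p$
is differentiable there, and by symmetry on $(-\infty,0)$. If $\mu>\mu_c$,
concavity gives $M_L(\mu,h)\le h\sup_L\chi_L(\mu)$. So $m_+(\mu,0)=0$.
\end{proof}

We now use the following theorem of \cite{ABF87}. Consider an Ising ferromagnet
with translation invariant pair couplings on a finite discrete torus, in a
field $k\ge0$. Let $\beta$ multiply the whole Hamiltonian. Then at $\beta=1$
the magnetization satisfies
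\begin{equation}\label{eq:abf}
m\le k\,\partial_km+m^3+m^2\partial_\beta m .
\end{equation}
The sides of the torus need not be equal, since a product of cyclic groups
embeds in a cubic torus, which then splits into non-interacting copies.

\begin{lemma}\label{lem:sharp}
If $h=0$ and $\mu<\mu_c$, then \eqref{eq:mf} holds.
\end{lemma}

\begin{proof}
Apply \eqref{eq:abf} to \eqref{eq:ising} with $J=0$. Then $m=\theta M$ and
$\theta^2b_N=3\lambda\eps^2$. As $N\to\infty$,
\[
\partial_\beta M=\frac{b_N}2\sum_x\Cov(\phi_0,\phi_x^2)+O(1)
=-b_N\eps^{-2}\partial_\mu M+O(1).
\]
Divide \eqref{eq:abf} by $\theta$ and let $N\to\infty$. For the measure
\eqref{eq:lattice} we obtain
\begin{equation}\label{eq:abf2}
M\le h\,\partial_hM-3\lambda M^2\partial_\mu M .
\end{equation}
The constant does not depend on $\eps$ or $L$.

The map $h\mapsto M$ is an increasing analytic bijection of $[0,\infty)$. Write
its inverse as $h=M\psi(\mu,M)$, so that $1/\psi(\mu,0)$ is the lattice
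susceptibility. Then \eqref{eq:abf2} reads
$\partial_M\psi\le3\lambda M\partial_\mu\psi$. Hence
$s\mapsto\psi(\mu+\frac32\lambda(M^2-s^2),s)$ is nonincreasing on $[0,M]$, and
\[
h/M=\psi(\mu,M)\le\psi(\mu+\tfrac32\lambda M^2,0).
\]
The susceptibility decreases with $\mu$. Letting $\eps\to0$, we obtain
\[
\tfrac32\lambda M_L(\mu,h)^2<\mu'-\mu\quad\Longrightarrow\quad
h\chi_L(\mu')\le M_L(\mu,h).
\]
Take $\mu<\mu'<\mu_c$ and $h>0$. Along some sequence $L\to\infty$ we have
$\chi_L(\mu')\to\infty$, while $M_L(\mu,h)$ stays bounded. So
$\frac32\lambda m_+(\mu,h)^2\ge\mu'-\mu$ by \eqref{eq:sandwich}. Let
$h\downarrow0$ and $\mu'\uparrow\mu_c$.
\end{proof}

\section{The critical point}

For $\mu_c<\mu\le\mu_c+1$ and $0\le h\le1$ let $\av{\cdot}_h$ denote
expectation under the unique invariant measure. Let $M(\mu,h)$ be its
magnetization, $G_h$ its two-point function, and
$e(\mu,h)=\av{\wick{\phi^2}}_h$ its energy. \emph{All constants in this section
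are uniform in these $\mu$ and $h$.} We write $x=(x_0,x_1)$, and $\tau_x$ for
translations.

By uniqueness and Lemma \ref{lem:apriori}, the remainders of the torus
solutions converge to $v^+$ in $\cC^{3/2}_{\rm loc}$, with all moments. So the
correlation inequalities and reflection positivity pass to $\av{\cdot}_h$. By
Euclidean invariance, reflection positivity holds for every line.

Let $G^{\rm fr}$ be the covariance of $Z(0)$. For a test function $\zeta$ with
$\int\zeta=1$, stationarity gives
\[
(G_h-G^{\rm fr})(x)=\E\big[(2Z(0)+v^+(0))\big(\zeta\,v^+(0,x+\cdot)\big)\big].
\]
Since $2-2\alpha>3/2$, this function is bounded in $\cC^{3/2}(\R^2)$. Its value
at $0$ is $e(\mu,h)$. The function $G_h$ is radial, and we write $G_h(R)$ for
its value at distance $R$. By reflection positivity it decreases with $R$.
With \eqref{eq:ghs} this gives
\begin{equation}\label{eq:decay}
0\le G_h^T(R)\le\frac C{hR^2},\qquad
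G_0(R)\le\frac{\sup_L\chi_L(\mu)}{\pi R^2}.
\end{equation}

\subsection{H\"older continuity of the energy}

The first lemma concerns Ising models. Its Step 1 is the argument of Aizenman,
Kesten and Newman \cite{AKN87}, which Hutchcroft \cite{Hut23} adapted to double
random currents; see also \cite{X26}. Step 2 converts it into a bound on the
energy. A qualitative continuity statement on amenable graphs is due to Raoufi
\cite{Rao20}.

\begin{lemma}\label{lem:currents}
In the model \eqref{eq:ising} with $J=1$ and $N$ large, put $m=\av{\sigma_u}$.
There is an absolute constant $C$ such that, for every dimer $uv$,
\[
k\,\partial_k\av{\sigma_u\sigma_v}\le Cm\big(km\av{\mathfrak h^4}\big)^{1/8}.
\]
\end{lemma}

\begin{proof}
A current $n$ assigns a nonnegative integer to each pair of spins, and to a
ghost edge of coupling $k$ at each spin. Its weight is
$\prod_eJ_e^{n_e}/n_e!$, and its sources are the spins of odd degree. Let
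$\bW^{\mathcal A,\mathcal B}$ be the measure on pairs $(n_1,n_2)$ with sources
$\mathcal A,\mathcal B$, normalized so that $\bP=\bW^{\emptyset,\emptyset}$ is
a probability. Its mass is $\av{\sigma_{\mathcal A}}\av{\sigma_{\mathcal B}}$.

An edge is open if $n_1+n_2>0$ on it. Let $K_w$ be the cluster of $w$, ghost
edges excluded. A spin is \emph{green} if its ghost edge is open, and a cluster
is green if it contains a green spin. The switching lemma (see \cite{ABF87})
states that, for functions $F$ of $n_1+n_2$,
\[
\bW^{\mathcal A,\{w\}}[F]
=\bW^{\mathcal A\triangle\{w\},\emptyset}[F;\,K_w\text{ green}].
\]
Let $\mathcal T$ be the event that $K_u$ and $K_v$ are distinct and both green.

\step{Step 1.} We prove that
\begin{equation}\label{eq:akn}
\bP[\mathcal T]\le C\big(km\av{\mathfrak h^4}\big)^{1/2}.
\end{equation}
Call a dimer \emph{active} if $n_1,n_2$ are both even on it and each endpoint
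has some other open edge, possibly its ghost edge. Condition on the currents
off the dimers, on their parities on the dimers, and on the currents on
inactive dimers. The active dimers are then open independently with probability
$\varrho=1-\cosh^{-2}J_N$.

Give an active dimer the score $1$ if it is closed and $-(1-\varrho)/\varrho$
if it is open. The scores are bounded and centred. For a set $K$ of spins let
$Q(K)$ be the number of active dimers touching $K$, and $\xi(K)$ their total
score. Explore the clusters of a given set of spins, one active dimer at a
time. This represents their total score as a random walk $\Sigma_j$ stopped at
time $Q$. In particular the union of the green clusters has mean score zero.

A dimer that joins two distinct green clusters is active and closed. These are
exactly the dimers counted twice in $\sum_{K\text{ green}}\xi(K)$. So their
expected number equals the expectation of this sum. For $R>0$ the sum is at
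most
\[
\sum_{w\text{ green}}|\xi(K_w)|\,1_{Q(K_w)\le R}
+\sum_{w\text{ in an active dimer}}\frac{|\xi(K_w)|}{Q(K_w)}\,1_{Q(K_w)>R}.
\]
Doob's inequality gives $E\max_{j\le R}|\Sigma_j|\le CR^{1/2}$ and
$E\sup_{j>R}|\Sigma_j|/j\le CR^{-1/2}$. Using transitivity and optimizing over
$R$, we get
\[
\bP[\mathcal T]\le C\big(\bP[u\text{ green}]\;\bP[uv\text{ active}]\big)^{1/2}.
\]
The ghost edge at $u$ carries mean current $km$ in each copy, so
$\bP[u\text{ green}]\le2km$. Let $D_i(u)$ be the total of $n_i$ on the edges at
$u$ other than $uv$. If $uv$ is active, parity gives $D_i(u)\ge2$ and
$D_j(v)\ge2$ for some $i,j$. Differentiating the partition function in the
couplings shows that $D_i(u)(D_i(u)-1)D_j(v)(D_j(v)-1)$ has mean
$\av{\mathfrak h^4}$ if $i=j$, and $\av{\mathfrak h^2}^2$ otherwise. Thus
$\bP[uv\text{ active}]\le\av{\mathfrak h^4}$, and \eqref{eq:akn} follows.

\step{Step 2.} We prove that
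$k\,\partial_k\av{\sigma_u\sigma_v}\le2m\bP[\mathcal T]^{1/4}$.

Let $S$ be the union of the clusters that are not green. Let $G_S$ be the zero
field two-point function of the model restricted to $S$, extended by zero, and
put $\chi_S=\sum_wG_S(u,w)$. By switching,
\[
\Cov(\sigma_u\sigma_v,\sigma_w)
=\bW^{\{u,v\}\triangle\{w\},\emptyset}[w\in S].
\]
A cluster in $S$ contains an even number of sources of each current. So on this
event exactly one of $u,v$ lies in $K_w$. Conditioning on $S$, summing over $w$
and using the symmetry between $u$ and $v$, we find
\begin{equation}\label{eq:der}
\partial_k\av{\sigma_u\sigma_v}=2\,\bW^{\{v\},\emptyset}[\chi_S].
\end{equation}

Conditioning on $S$ also shows that $\bW^{\{v\},\emptyset}[G_S(u,w)G_S(u,w')]$
is the weight of the pairs with sources $\{u,v\}\triangle\{w\}$ and
$\{u\}\triangle\{w'\}$ in which $K_u$ is not green, contains $w,w'$, and does
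not contain $v$. Add one unit to $n_1$ on the ghost edge at $w$, and one unit
to $n_2$ on the ghost edge at $w'$. This multiplies the weight by $k^2$. The
spins $w,w'$ can be recovered from the result, as they carry the only ghost
currents in $K_u$. Hence
\[
k^2\,\bW^{\{v\},\emptyset}[\chi_S^2]\le\bW^{\{u,v\},\{u\}}[v\notin K_u]
=\bW^{\{u\},\{u\}}[m_{K_u}].
\]
Here $m_K$ is the magnetization at $v$ after the spins in $K$ are deleted, and
$m_K=0$ if $v\in K$. The equality follows by conditioning on $K_u$.

Under $\bP$, given $K_u$, the probability that $v$ lies in a different green
cluster is $m_{K_u}^2$, by switching in the complement of $K_u$. Switching once
more gives $\bW^{\{u\},\{u\}}[m_{K_u}^2]=\bP[\mathcal T]$. The measures
$\bW^{\{v\},\emptyset}$ and $\bW^{\{u\},\{u\}}$ have masses $m$ and $m^2$. Two
applications of the Cauchy--Schwarz inequality yield
\[
\big(k\,\bW^{\{v\},\emptyset}[\chi_S]\big)^2
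\le m\,\bW^{\{u\},\{u\}}[m_{K_u}]\le m^2\,\bP[\mathcal T]^{1/2}.
\]
Together with \eqref{eq:der} and \eqref{eq:akn} this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:energy}
For $0<h\le1$ we have $e(\mu,h)-e(\mu,0)\le Ch^{1/9}$.
\end{lemma}

\begin{proof}
Let $e_L$ be the energy of $\nu_{L,h}$, and
$e_L^\eps=\av{\phi_x^2}-c_\eps$ the lattice energy. Both $m$ and
$\av{\mathfrak h^4}$ increase with $k$, so Lemma \ref{lem:currents} can be
integrated from $0$ to $k$. We have $km=h\eps^2M/(2N)$, which is a constant
times $\theta^4hM/\lambda$. Letting $N\to\infty$ with Lemma \ref{lem:ising},
we get for the measure \eqref{eq:lattice}
\[
e_L^\eps(\mu,h)-e_L^\eps(\mu,0)\le CM\big(hM\av{\phi_x^4}/\lambda\big)^{1/8}.
\]
Take $L$ odd and $\eps=L^{-20}$. By Lemma \ref{lem:rate} the right side is at
most $Ch^{1/8}\log L$. By \eqref{eq:leb} and \eqref{eq:ghs} we also have
$-\partial_\mu e_L^\eps(\mu,h)\le Ch^{-1}\log^2L$. Both bounds are locally
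uniform in $\mu\in\R$.

Apply Lemma \ref{lem:thermo} with $O(y)=-y^2/2$ and $\ell=L-10$, letting the
other torus grow to infinity. Then apply Lemma \ref{lem:rate} and convexity of
the logarithms of the partition functions in $\mu$. For $0<\delta\le1$ this
gives
\[
e(\mu,h)\le e_L(\mu-2\delta,h)+C\delta^{-1}L^{-1/4}
\le e_L^\eps(\mu-3\delta,h)+C\delta^{-1}L^{-1/4}.
\]
In the same way
$e(\mu,0)\ge e_L^\eps(\mu+3\delta,0)-C\delta^{-1}L^{-1/4}$. Altogether
\[
e(\mu,h)-e(\mu,0)\le
C\big(\delta^{-1}L^{-1/4}+\delta h^{-1}\log^2L+h^{1/8}\log L\big).
\]
Choose $\delta=h^2$ and $L\ge13$ of order $h^{-12}$.
\end{proof}

\subsection{Decorrelation of even observables}

We now pass from coinciding points to distant points, by a quantitative form of
an argument of Lebowitz \cite{Leb77}.

\begin{lemma}\label{lem:ratio}
Let $R\ge1$ and $0<h\le1$, and suppose $\mathfrak g=\min(1,G_h(R+3))>0$. Then
\[
0\le G_h(x)-G_0(x)\le CR\,\mathfrak g^{-2}h^{1/54}\qquad\text{for }|x|\le R .
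\]
\end{lemma}

\begin{proof}
Put $D=G_h-G_0\ge0$ and $r=h^{2/27}$. The function $D$ is even and bounded in
$\cC^{3/2}$, and $D(0)\le Cr^{3/2}$ by Lemma \ref{lem:energy}. So
$D\le Cr^{3/2}$ on $B(0,3r)$. Let $\rho\ge0$ be a radial mollifier at scale
$r$, supported in $B(0,r)$. Put
\[
\bar G_h=G_h*\rho,\qquad \mathcal R=(\bar G_0/\bar G_h)*\rho .
\]
On $B(0,R+2)$ we have $\mathfrak g\le\bar G_h\le C\log(2/r)$. In particular
$1-\mathcal R(0)\le Cr^{3/2}/\mathfrak g$.

Let $\phi,\phi'$ be independent, with fields $h$ and $0$. For $y,z\in B(0,R)$
with $|y-z|\le r$, put $\rho_y=\rho(\cdot-y)$ and
\[
U_\pm=\phi_-(\rho_y)\phi_+(\rho_z)\pm\phi_+(\rho_y)\phi_-(\rho_z),\qquad
f(x)=\frac{\rho(x)}{\bar G_h(x-y)\bar G_h(x-z)} .
\]
Then $U_-=\phi(\rho_y)\phi'(\rho_z)-\phi(\rho_z)\phi'(\rho_y)$ and
$U_+=\phi(\rho_y)\phi(\rho_z)-\phi'(\rho_y)\phi'(\rho_z)$. Hence
\[
\av{(\phi\phi')(f)\,U_-}=\mathcal R(z)-\mathcal R(y),\qquad
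\av{U_+}\le Cr^{3/2}.
\]
On the lattice, $\phi\phi'=\frac12(\phi_+^2-\phi_-^2)$ is a function of
$(|\phi_+|,|\phi_-|)$. Let $\hat U_\pm$ be the conditional expectations of
$U_\pm$ given these absolute values. By (D) and Griffiths' inequality,
$|\hat U_-|\le\hat U_+$. H\"older's inequality gives, for integers $q\ge2$,
\[
|\av{(\phi\phi')(f)\,U_-}|\le
\av{U_+}^{1-1/q}\,\|(\phi\phi')(f)\|_{2q}\,\|U_+\|_2^{1/q}.
\]
Since $0\le f\le\mathfrak g^{-2}\rho$, Griffiths' inequality also gives
$\|(\phi\phi')(f)\|_{2q}\le\mathfrak g^{-2}\|(\phi\phi')(\rho)\|_{2q}$. These
inequalities pass to the limits $\eps\to0$ and $L\to\infty$.

In the limit, $\phi$, $\phi'$ and $\phi\phi'=(Z+v)(Z'+v')$ have local
$\cC^{-\beta}$ norms with all moments, for every $\beta>0$. So
$\|(\phi\phi')(\rho)\|_{2q}$ and $\|U_+\|_2$ are $O(r^{-\beta})$ for every
$\beta>0$. Taking $q$ large, we obtain
$|\mathcal R(z)-\mathcal R(y)|\le C\mathfrak g^{-2}r^{4/3}$.

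Summing over at most $2R/r$ steps gives
$1-\mathcal R\le CR\mathfrak g^{-2}r^{1/3}$ on $B(0,R)$. There
\[
D\le D*\rho*\rho+Cr\le C\log(2/r)(1-\mathcal R)+Cr
\le CR\mathfrak g^{-2}r^{1/4}.\qedhere
\]
\end{proof}

Fix a sharp-time test function $f_0=\delta_0\otimes\zeta_0$, where
$\zeta_0\ge0$ is smooth, compactly supported and of integral $1$. Let
$f_1,\dots,f_n$ be translates of $f_0$, put $f=\sum_jf_j$, and let
\[
F=\Upsilon(\phi(f_1),\dots,\phi(f_n))
\]
with $\Upsilon$ smooth and bounded. Part (i) of the next lemma is a form of
Newman's inequality \cite{New80}.

\begin{lemma}\label{lem:decor}
(i) If $\Upsilon$ is odd and its first partial derivatives are bounded by $H$,
then
\[
\av{F\,\tau_xF}_0\le H^2G_0(f,\tau_xf).
\]

(ii) Let $\Upsilon$ be even, with second partial derivatives bounded by $H$.
Let $\operatorname{supp}f$ have diameter at most $R$, where $R\ge1$, and
distance at least $\ell\ge1$ from a closed half plane. Let $F'$ take values in
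$[0,2]$ and depend only on the field in that half plane. Then, at $h=0$,
\[
\Cov(F,F')^2\le C(f_0)\,H^2n^4R\,\min(1,G_0(R+3))^{-2}\,\ell^{-1/54}.
\]
\end{lemma}

\begin{proof}
In a finite Ising ferromagnet, reveal the spins one at a time. At each step,
couple monotonically the two conditional laws given the value of the new spin.
The martingale decomposition of a covariance then takes the form
\begin{equation}\label{eq:cov}
\Cov(a,b)=\int\big(a(\sigma^1)-a(\sigma^2)\big)
\big(b(\sigma^3)-b(\sigma^4)\big)\,d\Pi,
\end{equation}
where $\Pi$ is a positive measure that does not depend on $a,b$ and is carried
by $\{\sigma^1\ge\sigma^2,\ \sigma^3\ge\sigma^4\}$. For (i), apply this on the
lattice to the signs of $\phi$ given $|\phi|$. Odd functions have conditional
mean zero, and the increments of $F$ are bounded by those of $H\phi(f)$. Then
pass to the limit.

For (ii), let $\Theta$ be the reflection in the boundary of the half plane.
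Reflection positivity gives $\Cov(F,F')^2\le\Cov(F,\Theta F)$. Take two
independent lattice fields with $h=0$. The function $F(\phi)-F(\phi')$ is odd
in $\phi_+$ and odd in $\phi_-$. Its mixed derivatives in $\phi_+(f_i)$ and
$\phi_-(f_j)$ are bounded by $H$. So its mixed increments are bounded by those
of $H\phi_+(f)\phi_-(f)$. Apply \eqref{eq:cov} to each of the two independent
sign fields in (D). This gives
\[
\Cov(F,\Theta F)\le
\tfrac{H^2}2\av{\phi_+(f)\phi_-(f)\phi_+(\Theta f)\phi_-(\Theta f)}
=\tfrac{H^2}4\Cov\big(\phi(f)^2,\phi(\Theta f)^2\big),
\]
and the inequality passes to the limit.

By Griffiths' inequality and \eqref{eq:leb}, for any $h>0$ the last covariance
is at most
\[
4G_h(f,\Theta f)\,G_h^T(f,\Theta f)+G_h(f,f)^2-G_0(f,f)^2 .
\]
By \eqref{eq:decay} and Lemma \ref{lem:ratio} this is at most
$Cn^4\big(h^{-1}\ell^{-2}+R\min(1,G_0(R+3))^{-2}h^{1/54}\big)$. Take
$h=1/\ell$.
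\end{proof}

\subsection{A consequence of locality}

We need two standard facts from constructive field theory. Let $B$ be a bounded
continuous real function of finitely many time-zero fields
$\phi(\delta_0\otimes\zeta_j)$, with all $\zeta_j$ supported in a compact set
$I\subset\R$. Put $\Gamma(x)=\av{B\,\tau_xB}_0$.

First, $\av{\cdot}_0$ is Euclidean invariant, reflection positive and mixing.
By the Griffiths and GHS inequalities it satisfies
$\av{e^{\phi(f)}}_0\le\exp(\frac12\sup_L\chi_L\,\|f\|_2^2)$. The
Osterwalder--Schrader theorem \cite[Section 6.1 and Chapter 19]{GlJ87}
therefore gives the \emph{spectrum condition}:
\begin{equation}\label{eq:spec}
\Gamma(x)=\int e^{-|x_0|\omega}e^{ikx_1}\,\varsigma(d\omega,dk),\qquad
\operatorname{supp}\varsigma\subset\{|k|\le\omega\}.
\end{equation}
Here $\varsigma$ is a finite positive measure. It is even in $k$, by invariance
under time reflection.

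Second, let $H_L$ be the $P(\Phi)_2$ Hamiltonian on the circle of length $L$,
and let $B_y$ be the multiplication operator $\tau_{(0,y)}B$. For
$0\le t\le L$, the Feynman--Kac formula \cite{HK74,GJ05} reads
\begin{equation}\label{eq:fk}
\int B\,\tau_{(t,y)}B\,d\nu_{L,0}
=\frac{\operatorname{Tr}\big(e^{-(L-t)H_L}Be^{-tH_L}B_y\big)}
{\operatorname{Tr}e^{-LH_L}} .
\end{equation}
Moreover the dynamics has \emph{finite propagation speed}: $e^{itH_L}Be^{-itH_L}$
commutes with $B_y$ whenever $|t|<\operatorname{dist}(I,I+y)$. This follows
from the free case by the Trotter formula \cite{Seg67,GJ05}.

The next lemma is where dimension two is essential. It is related to Coleman's
theorem \cite{Col73}, and it uses finite propagation speed in the same way as
the finite range decompositions of \cite{Bau13}.

\begin{lemma}\label{lem:local}
There is an absolute constant $C_0$ with the following property. If $I$ is a
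union of three intervals of length $r\ge2$, then for $t\ge r^2$ and $|x|\le t$,
\[
\Gamma(0)-\Gamma(x)\le C_0\,\frac{\log t}{\log r}\,
\big(\Gamma(0)-\Gamma(r^2,0)\big).
\]
\end{lemma}

The bound does not depend on the distances between the three intervals.

\begin{proof}
\textbf{Step 1.} Expand \eqref{eq:fk} in a real eigenbasis of $H_L$. It becomes
$\int e^{-t\omega}\varsigma_y^L(d\omega)$. By polarization, $\varsigma^L_y$ is
a difference of the positive measures on $\R$ associated with
$(B\pm B_y)/2$. The Laplace transforms of these measures converge as
$L\to\infty$ for every $t\ge0$, including $t=0$. So the measures converge
weakly. Finite propagation speed gives
$\int\sin(s\omega)\varsigma_y^L(d\omega)=0$ for
$|s|<\operatorname{dist}(I,I+y)$ and large $L$. In the limit,
\begin{equation}\label{eq:causal}
\int\sin(s\omega)e^{iky}\,d\varsigma=0\qquad
\text{for }|s|<\operatorname{dist}(y,I-I).
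\end{equation}

\step{Step 2.} Fix an even smooth probability density $\psi$ supported in
$[-\frac12,\frac12]$, and put $\vartheta(\omega)=\omega\hat\psi(\omega)^2$.
Then $\vartheta\ge0$ on $[0,\infty)$ and $\vartheta(\omega)\ge c\omega$ on
$[0,1]$. Also $\vartheta(T\omega)$ is a superposition of the functions
$\sin(s\omega)$ with $|s|\le T$. For $T\ge r$ put
\[
\Gamma_T(y)=\int\vartheta(T\omega)e^{iky}\,d\varsigma .
\]
By \eqref{eq:causal}, $\Gamma_T$ vanishes outside a set of measure $36T$. Also
$|\Gamma_T|\le\Gamma_T(0)$. So the $k$-marginal of
$\vartheta(T\omega)\varsigma$ has a density bounded by $CT\Gamma_T(0)$. Since
$|k|\le\omega$ on the support of $\varsigma$, we conclude that
\begin{equation}\label{eq:low}
\int_{\omega\le u}\omega\,d\varsigma\le Cu\,\Gamma_T(0)\qquad
\text{for }0<u\le1/T .
\end{equation}

\step{Step 3.} Put $\mathcal E=\int\min(1,r^2\omega)\,d\varsigma$. Then
$\mathcal E\le2(\Gamma(0)-\Gamma(r^2,0))$. We have
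$\int_r^{r^2}\vartheta(T\omega)\,dT/T\le C\min(1,r^2\omega)$. So some
$T\in[r,r^2]$ satisfies $\Gamma_T(0)\le C\mathcal E/\log r$. By
\eqref{eq:spec},
\[
\Gamma(0)-\Gamma(x)\le C\int\min(1,t\omega)\,d\varsigma .
\]
The region $\omega>r^{-2}$ contributes at most $C\mathcal E$. By
\eqref{eq:low}, the region $\omega\le1/t$ contributes at most $C\Gamma_T(0)$,
and so does each of the $O(\log t)$ dyadic shells in between.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:general} and Lemmas \ref{lem:easy} and \ref{lem:sharp}, it
remains to prove that $m:=m_+(\mu_c,0)$ vanishes. Suppose that $m>0$. We will
contradict \eqref{eq:decay} for some $\mu>\mu_c$. The construction is a form of
von Neumann's error correction by majorities \cite{vN56}.

\step{Iterated majorities.}
Put $K=1000$ and $\eta=1/(9+9C_0K^2)$. Let $\Psi:\R\to[-1,1]$ be smooth and
odd, with $\Psi=1$ on $[m/2,\infty)$. The function $f_0$ and a large number
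$r_0$ with $\operatorname{supp}\zeta_0\subset[0,r_0]$ will be chosen below. Set
$r_{n+1}=r_n^K$, $\ell_n=r_{n+1}/4$, and
\begin{gather*}
\Maj(a_0,a_1,a_2)=\tfrac12(a_0+a_1+a_2-a_0a_1a_2),\\
B_0=\Psi(\phi(f_0)),\qquad
B_{n+1}=\Maj\big(B_n,\tau_{(0,\ell_n)}B_n,\tau_{(0,2\ell_n)}B_n\big).
\end{gather*}
Then $B_n$ is odd, takes values in $[-1,1]$, and depends on the time-zero field
in $[0,r_n]$. It is a multi-affine function of $3^n$ translates of $B_0$. A
multi-affine function bounded by $1$ on the cube has all partial derivatives
bounded by $1$ there. So Lemma \ref{lem:decor} applies to $B_n$, and to
$1-B_n\tau_{(s,0)}B_n$, with a constant $H$ that depends only on $\Psi$.

Consider the statement
\[
(\mathrm H_n)\qquad\mathfrak d_n(x):=1-\av{B_n\,\tau_xB_n}_0\le\eta\quad
\text{for all }|x|\le r_{n+1}.
\]
By Lemma \ref{lem:decor}(i), $(\mathrm H_n)$ implies
\begin{equation}\label{eq:lower}
G_0(r_{n+1}/2)\ge c\,9^{-n},
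\end{equation}
with $c$ depending only on $\Psi$. If this holds for all $n$, it contradicts
the second bound in \eqref{eq:decay}.

\step{The induction step.}
We show that $(\mathrm H_n)$ implies $(\mathrm H_{n+1})$ if $r_0$ is large,
depending on $f_0$ and $\Psi$ but not on $\mu$ or $n$. Write $\ell=\ell_n$ and
$s=r_n^2$. Put $a_i=\tau_{(0,i\ell)}B_n$ and $a_i'=\tau_{(s,i\ell)}B_n$ for
$i=0,1,2$. Then
\begin{equation}\label{eq:maj}
1-\Maj(a)\Maj(a')\le\frac12\sum_{i=0}^2(1-a_ia_i')(1-b_ic_i),
\end{equation}
where $(b_0,c_0)=(a_1,a_2)$, $(b_1,c_1)=(a_0',a_2)$ and
$(b_2,c_2)=(a_0',a_1')$. Both sides are multi-affine, so it suffices to check
this for values $\pm1$. Replace $a$ by $a'$ one coordinate at a time. The
majority can change at step $i$ only if $a_i\ne a_i'$ and $b_i\ne c_i$, which
proves \eqref{eq:maj}.

Let $\hat b_i,\hat c_i$ be the translates of $b_i,c_i$ by $(\ell,0)$. Checking
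again at $\pm1$, we have
\[
1-b_ic_i\le(1-b_i\hat b_i)+(1-\hat b_i\hat c_i)+(1-\hat c_ic_i).
\]
Let $F=1-a_ia_i'$, and let $F'$ be one of the three terms on the right. Both
have expectation at most $\eta$, by $(\mathrm H_n)$. Moreover $F'$ depends on
the field in a half plane at distance at least $\ell/2$ from the support of
$F$. The function $F$ involves $2\cdot3^n\le r_n$ test functions, in a set of
diameter at most $R=2r_n^2$. By \eqref{eq:lower}, $G_0(R+3)\ge1/r_n$ when $r_0$
is large. Lemma \ref{lem:decor}(ii) gives, for large $r_0$,
\[
\Cov(F,F')^2\le Cr_n^{8-K/54}\le\eta^4 .
\]
So $\av{FF'}_0\le2\eta^2$, and \eqref{eq:maj} yields
$\mathfrak d_{n+1}(s,0)\le9\eta^2$.

The function $B_{n+1}$ depends on the time-zero field in three intervals of
length $r_n$. Let $\Gamma$ be its correlation function. Since
$\Gamma(s,0)\le\Gamma(0)\le1$, both $1-\Gamma(0)$ and $\Gamma(0)-\Gamma(s,0)$
are at most $9\eta^2$. Apply Lemma \ref{lem:local} with $r=r_n$ and
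$t=r_{n+2}=r_n^{K^2}$. For $|x|\le r_{n+2}$ we obtain
\[
\mathfrak d_{n+1}(x)\le9\eta^2(1+C_0K^2)=\eta .
\]
This is $(\mathrm H_{n+1})$.

\step{The initial step.}
Write $\bar\phi=\phi(f_0)$. Suppose that
\begin{equation}\label{eq:base}
\av{\bar\phi^4}_0\le m^4+\delta,\qquad
\av{\bar\phi\,\tau_x\bar\phi}_0\ge m^2-\delta\quad\text{for }|x|\le r_1 .
\end{equation}
Expanding the squares shows that $\bar\phi\,\tau_x\bar\phi-m^2$ and
$\bar\phi-\tau_x\bar\phi$ have second moments at most $C(m)\delta$. So, with
probability close to $1$, both variables are near $m$ or both are near $-m$.
Hence \eqref{eq:base} implies $(\mathrm H_0)$ for a suitable
$\delta=\delta(m,\eta)>0$, which we now fix.

We choose $f_0$, $r_0$, $h$ and $\mu$, in this order. Let $\zeta_0$ be the
average of many consecutive integer translates of a fixed bump function. The
measure $\nu_+$ at $(\mu_c,0)$ is mixing and has all moments. By the ergodic
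theorem we can arrange that $\int\bar\phi^4\,d\nu_+\le m^4+\delta$. For
$\mu>\mu_c$, Griffiths' inequality bounds $\av{\bar\phi^4}_0$ by the same
moment at $(\mu_c,h)$, for any $h>0$. By right continuity of $X^+$, the latter
tends to $\int\bar\phi^4\,d\nu_+$ as $h\downarrow0$. So the first inequality in
\eqref{eq:base} holds for all $\mu>\mu_c$.

Next fix $r_0$ as required by the induction step. We have
$G_h\ge M(\mu,h)^2$. So Lemma \ref{lem:ratio} gives, for $|x|\le r_1$,
\[
\av{\bar\phi\,\tau_x\bar\phi}_0\ge
M(\mu,h)^2-Cr_1\min(1,M(\mu,h))^{-4}h^{1/54}.
\]
By \eqref{eq:ghs}, $M(\mu,h)\ge m-C(\mu-\mu_c)/h$. Choosing $h$ small, and then
$\mu>\mu_c$ close to $\mu_c$, gives the second inequality in \eqref{eq:base}.

For this $\mu$, statement $(\mathrm H_n)$ holds for every $n$. Then
\eqref{eq:lower} contradicts \eqref{eq:decay}. Hence $m_+(\mu_c,0)=0$, and the
proof is complete.\hfill$\Box$

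\begin{thebibliography}{DHYZ25}
\bibitem[ABF87]{ABF87} M. Aizenman, D. J. Barsky, R. Fern\'andez, The phase
transition in a general class of Ising-type models is sharp, J. Stat. Phys. 47
(1987), 343--374.
\bibitem[ADS15]{ADS15} M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random
currents and continuity of Ising model's spontaneous magnetization, Comm. Math.
Phys. 334 (2015).
\bibitem[AKN87]{AKN87} M. Aizenman, H. Kesten, C. M. Newman, Uniqueness of the
infinite cluster and continuity of connectivity functions for short and long
range percolation, Comm. Math. Phys. 111 (1987).
\bibitem[AKR97]{AKR97} S. Albeverio, Y. G. Kondratiev, M. R\"ockner, Ergodicity
for the stochastic dynamics of quasi-invariant measures with applications to
Gibbs states, J. Funct. Anal. 149 (1997).
\bibitem[Bau13]{Bau13} R. Bauerschmidt, A simple method for finite range
decomposition of quadratic forms and Gaussian fields, Probab. Theory Related
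Fields 157 (2013).
\bibitem[BD24]{BD24} R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for
the $\varphi^4_2$ and $\varphi^4_3$ measures, Comm. Pure Appl. Math. 77 (2024).
\bibitem[BDW25]{BDW25} R. Bauerschmidt, B. Dagallier, H. Weber, Holley--Stroock
uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606.
\bibitem[Col73]{Col73} S. Coleman, There are no Goldstone bosons in two
dimensions, Comm. Math. Phys. 31 (1973).
\bibitem[DD03]{DD03} G. Da Prato, A. Debussche, Strong solutions to the
stochastic quantization equations, Ann. Probab. 31 (2003).
\bibitem[DHYZ25]{DHYZ25} P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of
infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.
\bibitem[EHL26]{EHL26} D. van Engelenburg, L. Heeney, M. Lis, Double cluster
swapping for spin models: Pfaffian relations and sharpness, arXiv:2609.01362.
\bibitem[EMN76]{EMN76} R. S. Ellis, J. L. Monroe, C. M. Newman, The GHS and
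other correlation inequalities for a class of even ferromagnets, Comm. Math.
Phys. 46 (1976).
\bibitem[FS77]{FS77} J. Fr\"ohlich, B. Simon, Pure states for general
$P(\phi)_2$ theories: construction, regularity and variational equality, Ann.
of Math. 105 (1977).
\bibitem[GJ05]{GJ05} C. G\'erard, C. D. J\"akel, Thermal quantum fields without
cut-offs in $1+1$ space-time dimensions, J. Funct. Anal. 220 (2005).
\bibitem[GJS75]{GJS75} J. Glimm, A. Jaffe, T. Spencer, Phase transitions for
$\varphi^4_2$ quantum fields, Comm. Math. Phys. 45 (1975).
\bibitem[GlJ87]{GlJ87} J. Glimm, A. Jaffe, Quantum Physics: A Functional
Integral Point of View, 2nd ed., Springer, 1987.
\bibitem[GPPS22]{GPPS22} T. S. Gunaratnam, C. Panagiotis, R. Panis, F. Severo,
Random tangled currents for $\varphi^4$: translation invariant Gibbs measures
and continuity of the phase transition, arXiv:2211.00319.
\bibitem[GRS75]{GRS75} F. Guerra, L. Rosen, B. Simon, The $P(\phi)_2$ Euclidean
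quantum field theory as classical statistical mechanics, Ann. of Math. 101
(1975).
\bibitem[GRS76]{GRS76} F. Guerra, L. Rosen, B. Simon, Boundary conditions for
the $P(\phi)_2$ Euclidean field theory, Ann. Inst. H. Poincar\'e A 25 (1976).
\bibitem[GT20]{GT20} B. Gess, P. Tsatsoulis, Synchronization by noise for the
stochastic quantization equation in dimensions 2 and 3, Stoch. Dyn. 20 (2020).
\bibitem[HK74]{HK74} R. H\o egh-Krohn, Relativistic quantum statistical
mechanics in two-dimensional space-time, Comm. Math. Phys. 38 (1974).
\bibitem[HL15]{HL15} M. Hairer, C. Labb\'e, A simple construction of the
continuum parabolic Anderson model on $\R^2$, Electron. Commun. Probab. 20
(2015).
\bibitem[Hut23]{Hut23} T. Hutchcroft, Continuity of the Ising phase transition
on nonamenable groups, Comm. Math. Phys. 404 (2023), arXiv:2007.15625.
\bibitem[Leb77]{Leb77} J. L. Lebowitz, Coexistence of phases in Ising
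ferromagnets, J. Stat. Phys. 16 (1977).
\bibitem[Lig85]{Lig85} T. M. Liggett, Interacting Particle Systems, Springer,
1985.
\bibitem[LM72]{LM72} J. L. Lebowitz, A. Martin-L\"of, On the uniqueness of the
equilibrium state for Ising spin systems, Comm. Math. Phys. 25 (1972).
\bibitem[MoW20]{MoW20} A. Moinat, H. Weber, Space-time localisation for the
dynamic $\Phi^4_3$ model, Comm. Pure Appl. Math. 73 (2020).
\bibitem[MW17]{MW17} J.-C. Mourrat, H. Weber, Global well-posedness of the
dynamic $\Phi^4$ model in the plane, Ann. Probab. 45 (2017), arXiv:1501.06191.
\bibitem[New80]{New80} C. M. Newman, Normal fluctuations and the FKG
inequalities, Comm. Math. Phys. 74 (1980).
\bibitem[PQS07]{PQS07} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity
and decay estimates in superlinear problems via Liouville-type theorems II,
Indiana Univ. Math. J. 56 (2007).
\bibitem[Pre26]{X26} Polynomial one-arm decay for the critical Ising model in
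dimension three, preprint, arXiv:2612.12311.
\bibitem[PW81]{PW81} G. Parisi, Y. S. Wu, Perturbation theory without gauge
fixing, Sci. Sinica 24 (1981).
\bibitem[Rao20]{Rao20} A. Raoufi, Translation-invariant Gibbs states of the
Ising model: general setting, Ann. Probab. 48 (2020).
\bibitem[RZZ17]{RZZ17} M. R\"ockner, R. Zhu, X. Zhu, Ergodicity for the
stochastic quantization problems on the 2D-torus, Comm. Math. Phys. 352 (2017),
arXiv:1606.02102.
\bibitem[Seg67]{Seg67} I. E. Segal, Notes towards the construction of nonlinear
relativistic quantum fields I, Proc. Natl. Acad. Sci. USA 57 (1967).
\bibitem[SG73]{SG73} B. Simon, R. B. Griffiths, The $(\phi^4)_2$ field theory
as a classical Ising model, Comm. Math. Phys. 33 (1973).
\bibitem[TW18]{TW18} P. Tsatsoulis, H. Weber, Spectral gap for the stochastic
quantization equation on the 2-dimensional torus, Ann. Inst. H. Poincar\'e
Probab. Stat. 54 (2018).
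\bibitem[vN56]{vN56} J. von Neumann, Probabilistic logics and the synthesis of
reliable organisms from unreliable components, in Automata Studies, Princeton
University Press, 1956.
\end{thebibliography}
\end{document}
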